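# Modules without self-extensions over local symmetric algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Tachikawa's second conjecture fails for local algebras, in every characteristic. Over any field that is not algebraic over a finite field, we construct a finite dimensional local symmetric algebra $T$ and a non-free $T$-module $M$ with $\operatorname{Ext}^i_T(M,M)=0$ for all $i>0$. In particular, the Nakayama conjecture fails for an algebra over $\mathbb Q$ with two simple modules.

## Introduction

Let $T$ be a finite dimensional self-injective algebra over a field $k$, and let $M$ be a finitely generated $T$-module. Tachikawa's second conjecture [Ta] predicts that $M$ is projective if $\operatorname{Ext}^i_T(M,M)=0$ for all $i>0$. It is the self-injective case of the Auslander–Reiten conjecture [AR]. Our subject is the case in which $T$ is local, the noncommutative counterpart of an Artinian Gorenstein local ring.

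Much of the evidence for the conjecture came from local algebras. It holds for group algebras of $p$-groups [Ta], for local algebras with radical cube zero [Ho], [RZ], for commutative complete intersections [AB], and for quantum complete intersections [Xi]. There were also near misses. Schulz found non-free modules over local self-injective algebras whose self-extensions vanish in all degrees $i\geq 2$ [S1], and a counterexample over a quasi-Frobenius ring that is not an Artin algebra [S2]. Böhmler and Marczinzik obtained vanishing in degrees $1$ and $2$ over a commutative local self-injective algebra [BM].

Two recent preprints of OpenAI disprove the Auslander–Reiten conjecture [O1] and Tachikawa's second conjecture [O2]. Their algebras are defined over extensions of $\mathbb F_2(q,H_1,H_2)$. To our knowledge, no counterexample to Tachikawa's conjecture has been published over a local algebra, or in characteristic other than two. We prove the following (Theorem 4.2).

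**Theorem.** *Let $k$ be a field that is not algebraic over a finite field, and let $r\geq1$. There are a finite dimensional local symmetric $k$-algebra $T$ and pairwise non-isomorphic, indecomposable, non-free $T$-modules $M_1,\dots,M_r$ such that*
$$\operatorname{Ext}^i_T(M_a,M_b)=0\qquad\text{for all } i>0\text{ and all }a,b.$$

Consequently the Nakayama conjecture fails over each such field for an algebra with two simple modules, the least possible number (Corollary 4.3). Our algebras are not commutative.

We work with complete resolutions, as do Huneke and Jorgensen [HJ]. They splice a resolution of $M$ with the dual of a resolution of $M^*$, and read Ext on one half of the resulting complex and Tor on the other. Over their AB rings, shifting along this complex spreads eventual vanishing to every degree. We use the same complex where that fails, so that its cohomology is nonzero in finitely many degrees, and we move the unwanted class into degree $-1$. Their conversion between Ext and Tor then allows us to pass to a symmetric algebra.

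Other ideas are borrowed as well. Twisting by a scalar of infinite order goes back to Schulz [S1]; Jorgensen and Şega used it to construct Gorenstein rings that are not AB [JS]. The plan of Section 3 follows [O1], as we understand it: glue along two twisted bimodules, then correct degree zero by a bimodule obtained from a tensor square. The final use of a trivial extension follows [O2] in the same sense. No result of those preprints is assumed here. What we add is a characteristic-free input for this plan and a construction that makes the algebra local.

Section 1 collects facts on complete resolutions and triangular algebras. Section 2 is a computation over an algebra of dimension $16$. In Section 3 we obtain an object whose Tate cohomology lies in degrees $0$ and $-1$. Section 4 contains the passage to local algebras and the main theorem. We close with some questions.

## 1. Preliminaries

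Algebras are finite dimensional over $k$, and modules are finitely generated left modules. We write $\otimes$ for $\otimes_k$ and $D$ for $\operatorname{Hom}_k(-,k)$. Bimodules over $\Lambda$ are modules over $\Lambda^e=\Lambda\otimes\Lambda^{\mathrm{op}}$.

Let $\operatorname{Sg}(\Lambda)$ be the quotient of the bounded derived category $\mathrm D^b(\Lambda)$ by the perfect complexes. Set
$$\operatorname{Ext}^i_\Lambda(X,Y)=\operatorname{Hom}_{\mathrm D^b(\Lambda)}(X,Y[i]),\qquad \widehat{\operatorname{Ext}}{}^i_\Lambda(X,Y)=\operatorname{Hom}_{\operatorname{Sg}(\Lambda)}(X,Y[i]).$$

We use two formal facts. First, if two adjoint exact functors between bounded derived categories preserve perfect complexes, then they induce adjoint functors on the quotients, because the unit and counit descend. Second, if a bounded complex $V$ of bimodules is perfect on each side, then $V\otimes^{\mathbf L}_\Lambda-$ acts on $\operatorname{Sg}(\Lambda)$. It acts as zero if $V$ is perfect over $\Lambda^e$.

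### Complete resolutions

Suppose that $\Lambda$ is *Gorenstein*, meaning that it has finite injective dimension on both sides. For $X\in \mathrm D^b(\Lambda)$ put $X^*=\mathbf R\!\operatorname{Hom}_\Lambda(X,\Lambda)$. Choose projective resolutions $\mathbf F\to X$ and $\mathbf G\to\mathbf F^*$. The shifted cone of the dual map $\mathbf F\to\mathbf G^*$ is an acyclic complex of projectives $\mathbf C(X)$, a *complete resolution* of $X$. It fits into a degreewise split sequence
$$0\to\mathbf G^*[-1]\to\mathbf C(X)\to\mathbf F\to0 .$$

We need the following results of Buchweitz [Bu, §§4–6].

1. The complex $\operatorname{Hom}_\Lambda(\mathbf C(X),Y)$ computes $\widehat{\operatorname{Ext}}{}^*_\Lambda(X,Y)$.
2. Every object of $\operatorname{Sg}(\Lambda)$ is isomorphic to a *maximal Cohen–Macaulay* module, that is, a module $Z$ with $\operatorname{Ext}^{>0}_\Lambda(Z,\Lambda)=0$.
3. For such a $Z$ and any module $Y$, the group $\widehat{\operatorname{Ext}}{}^i_\Lambda(Z,Y)$ is $\operatorname{Ext}^i_\Lambda(Z,Y)$ when $i>0$, and is the stable Hom when $i=0$.

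For bounded $Y$ we have $\operatorname{Hom}_\Lambda(\mathbf G^*,Y)\cong\mathbf G\otimes_\Lambda Y$. Hence there is a long exact sequence
$$\cdots\to \mathrm H^i(X^*\otimes^{\mathbf L}_\Lambda Y)\to\operatorname{Ext}^i_\Lambda(X,Y)\to\widehat{\operatorname{Ext}}{}^i_\Lambda(X,Y)\to \mathrm H^{i+1}(X^*\otimes^{\mathbf L}_\Lambda Y)\to\cdots.\tag{1.1}$$
Its terms are finite dimensional. If $\Lambda$, $X$ and $Y$ are graded, it is a sequence of graded vector spaces.

The next lemma combines the conversion of [HJ, Lemma 1.1] with duality.

**1.2 Lemma.** *If $\Lambda$ is Gorenstein and $Z\in\operatorname{Sg}(\Lambda)$, then for $i\geq1$*
$$\widehat{\operatorname{Ext}}{}^i_\Lambda(Z,D\Lambda\otimes^{\mathbf L}_\Lambda Z)\cong D\,\widehat{\operatorname{Ext}}{}^{-i-1}_\Lambda(Z,Z).$$

*Proof.* We may take $Z$ to be a maximal Cohen–Macaulay module. From $D\Lambda\otimes_\Lambda\mathbf F\cong D(\mathbf F^*)$ we get $D\Lambda\otimes^{\mathbf L}_\Lambda Z\simeq D(Z^*)$. The left side is therefore
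$$\operatorname{Ext}^i_\Lambda(Z,D(Z^*))\cong D\operatorname{Tor}^\Lambda_i(Z^*,Z).$$
In negative degrees, $\operatorname{Hom}_\Lambda(\mathbf C(Z),Z)$ agrees with $(\mathbf G\otimes_\Lambda Z)[1]$. So its cohomology in degree $-i-1$ is $\operatorname{Tor}^\Lambda_i(Z^*,Z)$ for $i\geq1$. ∎

### Triangular algebras

**1.3 Definition.** Let $Q$ be a local self-injective algebra with residue field $k$. An algebra $\Lambda$ is *$Q$-triangular* if it has orthogonal idempotents $e_1,\dots,e_n$ with sum $1$, and identifications $e_i\Lambda e_i=Q$, such that

1. $e_i\Lambda e_j=0$ for $i<j$, and
2. every $e_i\Lambda e_j$ is free as a left and as a right $Q$-module.

The opposite of such an algebra is $Q^{\mathrm{op}}$-triangular. If $\Lambda'$ is $Q'$-triangular, then $\Lambda\otimes\Lambda'$ is $(Q\otimes Q')$-triangular, with the idempotents ordered lexicographically. In particular, $\Lambda^e$ is $Q^e$-triangular.

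**1.4 Lemma.** *Let $\Lambda$ be $Q$-triangular. If $N\in\mathrm D^b(\Lambda)$ and every $e_iN$ is perfect over $Q$, then $N$ is perfect. Moreover, $\Lambda$ is Gorenstein.*

*Proof.* Let $i$ be least such that $e_iN$ is not acyclic. The source of the multiplication map $\Lambda e_i\otimes_Qe_iN\to N$ is perfect. Its cone $N'$ satisfies the hypothesis, and $e_jN'$ is acyclic for $j\leq i$. The first claim follows by descending induction on $i$.

Duals of free $Q$-modules are free. Thus the first claim applies to $D\Lambda$ on either side, which gives the second. ∎

## 2. A Module with Two Tate Classes

From now on, $k$ is not algebraic over a finite field. Fix $q\in k^\times$ of infinite multiplicative order, and put $A=k[x]/(x^2)$.

**2.1 Construction.** Let $U=Au\oplus Aw$ be the $A$-bimodule that is free on $u,w$ as a left module, with
$$ux=xu,\qquad wx=q\,xw .$$
Let $P=AyA$ be the free bimodule on one generator $y$. The formulas
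$$\ell(u)=xy+yx,\qquad \ell(w)=xy+q^{-1}yx$$
define a bimodule map $\ell:U\to P$. Form the algebra
$$C=\begin{pmatrix}A&0&0\\ U&A&0\\ P&Ac&A\end{pmatrix},$$
where $Ac$ is a copy of the bimodule $A$, and $c\cdot f=\ell(f)$ for $f\in U$. It is $A$-triangular.

The corner $I=e_3Ce_1$ is an ideal of $C$. It is isomorphic to the projective bimodule $Ce_3\otimes e_1C$. Put $\bar C=C/I$, and let $b:I\to C$ be the inclusion.

We display a $C$-module $N$ as $(e_1N,e_2N,e_3N)$. The modules $K_j=Ce_j\otimes_Ak$ are
$$K_1=(k,\ ku\oplus kw,\ Ay),\qquad K_2=(0,\ k,\ kc),\qquad K_3=(0,\ 0,\ k).$$
In $K_1$ we have $cu=cw=xy$. So there is an exact sequence
$$0\to K_3\xrightarrow{\ \cdot c\ }K_2\xrightarrow{\ \cdot(w-u)\ }K_1\to S\to0,\tag{2.1.1}$$
which defines $S$. If $g$ denotes its generator, then $S$ has basis $g$, $ug=wg$, $yg$, $xyg$.

The multiplication map $I\otimes_CS\cong Ce_3\to S$ is injective. Hence $\bar C\otimes^{\mathbf L}_CS$ is the module $\bar S=(k,k,0)$, and we have an exact sequence
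$$0\to I\otimes_CS\to S\to\bar S\to0.\tag{2.1.2}$$

**2.2 Proposition.** *With this notation, the following hold.*

1. $S^*\otimes^{\mathbf L}_C\bar S\simeq0$.
2. *$\operatorname{Ext}^i_C(S,I\otimes_CS)$ is $k$ for $i=2$ and is zero otherwise.*
3. *$\operatorname{Ext}^i_C(S,S)$ is $k$ for $i=0$ and is zero otherwise.*
4. *There is a morphism $a:C\to I[2]$ in $\mathrm D^b(C^e)$ such that $b[2]\circ a=0$ and the induced class $a_S\in\operatorname{Ext}^2_C(S,I\otimes_CS)$ is nonzero.*

*Proof.* The module $K_j$ has the complete resolution
$$\cdots\to Ce_j\xrightarrow{\cdot x}Ce_j\xrightarrow{\cdot x}Ce_j\to\cdots .$$
Thus $\operatorname{Ext}^*_C(K_j,N)=\operatorname{Ext}^*_A(k,e_jN)$ for every module $N$, and likewise for $\widehat{\operatorname{Ext}}$.

(1). Put $v_i=q^{-i}w-u$ for $i\in\mathbb Z$. Since $v_ix=xv_{i-1}$, right multiplication by $v_i$ in degree $i$ lifts $K_2\to K_1$ to the complete resolutions. On $\bar S$, the element $x$ acts as zero, $u$ and $w$ act in the same way, and $e_3\bar S=0$. Therefore (2.1.1) gives an exact sequence
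$$\cdots\to\operatorname{Ext}^i_C(S,\bar S)\to\operatorname{Ext}^i_A(k,k)\xrightarrow{\ q^{-i}-1\ }\operatorname{Ext}^i_A(k,k)\to\operatorname{Ext}^{i+1}_C(S,\bar S)\to\cdots,\tag{2.2.1}$$
and a compatible one for $\widehat{\operatorname{Ext}}$.

The middle map is bijective for $i\neq0$ and is zero for $i=0$. Both $\operatorname{Ext}^i_C(S,\bar S)$ and $\widehat{\operatorname{Ext}}{}^i_C(S,\bar S)$ are thus $k$ for $i=0,1$ and zero otherwise. The comparison map between them is bijective, because $\operatorname{Ext}^0_A(k,k)\to\widehat{\operatorname{Ext}}{}^0_A(k,k)$ is. Now apply (1.1).

(2). We have $I\otimes_CS=(0,0,A)$. So (2.1.1) gives $\operatorname{Ext}^i_C(S,I\otimes_CS)\cong\operatorname{Ext}^{i-2}_A(k,A)$.

(3). The kernel $(0,k,0)$ of $K_1\to S$ has no nonzero map to $S$, since $c$ acts injectively on $e_2S$. Hence the map
$$\operatorname{Ext}^1_C(S,S)\to\operatorname{Ext}^1_C(K_1,S)\cong\operatorname{Ext}^1_C(K_1,\bar S)$$
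is injective. It factors through $\operatorname{Ext}^1_C(S,\bar S)\to\operatorname{Ext}^1_C(K_1,\bar S)$, which is zero by (2.2.1). So $\operatorname{Ext}^1_C(S,S)=0$. It follows that the connecting map
$$\operatorname{Ext}^1_C(S,\bar S)\to\operatorname{Ext}^2_C(S,I\otimes_CS)\tag{2.2.2}$$
of (2.1.2) is injective, hence bijective. The long exact sequence of (2.1.2) now gives (3).

(4). In $\bar C$ we have $cU=0$. So $\bar C$ has a derivation $\partial$ that is the identity on $Aw$ and vanishes on the diagonal, on $Au$ and on $Ac$. Give the right module $E=\bar C\oplus\bar C\epsilon$ the left action
$$\lambda\,(m+m'\epsilon)=\lambda m+(\partial(\lambda)m+\lambda m')\epsilon .$$
Then $0\to\bar C\epsilon\to E\to\bar C\to0$ is an exact sequence of $C$-bimodules, and it defines a morphism $\bar C\to\bar C[1]$. Let $a$ be the composite
$$C\to\bar C\to\bar C[1]\to I[2],$$
whose last arrow comes from the triangle $I\to C\to\bar C\to I[1]$. Consecutive maps in a triangle compose to zero, so $b[2]\circ a=0$.

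Since (2.2.2) is bijective, $a_S=0$ would mean that $S\to\bar S$ lifts to $E\otimes_CS=\bar S\oplus\bar S\epsilon$. A lift would send $g$ to $g+tg\epsilon$ for some $t\in k$. This is impossible, because $(w-u)g=0$ in $S$, whereas
$$(w-u)(g+tg\epsilon)=wg\,\epsilon\neq0 .\qquad∎$$

## 3. Moving Tate Cohomology into Negative Degrees

Since $I\otimes_CS$ is projective, the proof above shows that $\widehat{\operatorname{Ext}}{}^*_C(S,S)$ lies in degrees $0$ and $1$. In this section we construct an object whose two classes lie in degrees $0$ and $-1$. Put
$$B=C\otimes C\otimes A,\qquad X=S\otimes S\otimes k .$$
The algebra $B$ is $A^{\otimes3}$-triangular. For a complex $V$ of $B$-bimodules that is perfect on each side, write
$$\mathcal H^i(V)=\widehat{\operatorname{Ext}}{}^i_B(X,V\otimes^{\mathbf L}_BX),\qquad \mathcal H^i=\mathcal H^i(B).$$

Give $B$ the grading in which $C\otimes C$ has weight $0$ and the variable of the last factor has weight $1$. Place $X$ in weight $0$.

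**3.1 Lemma.** *The weight zero part of $\bigoplus_i\mathcal H^i$ is one dimensional, spanned by the identity of $X$.*

*Proof.* By 2.2(3) and the Künneth formula, $\operatorname{Ext}^i_B(X,X)\cong\operatorname{Ext}^i_A(k,k)$. For $i\geq0$ this is one dimensional of weight $-i$. On the other hand,
$$X^*\otimes^{\mathbf L}_BX\simeq(S^*\otimes^{\mathbf L}_CS)^{\otimes2}\otimes(k^*\otimes^{\mathbf L}_Ak).$$
Here $k^*=kx$, so $\operatorname{Tor}^A_j(k^*,k)$ has weight $j+1>0$. Now take the weight zero part of (1.1). ∎

Let $V=C\otimes C\otimes U=Bu\oplus Bw$. Then $V\otimes_BX$ is a sum of two copies of $X$. We denote the two inclusions again by $u,w:X\to V\otimes_BX$.

**3.2 Lemma.** *There are a complex $Y$ of $B$-bimodules, perfect on each side, and a morphism $\gamma:V\to Y$ in $\mathrm D^b(B^e)$ such that*

1. *$\mathcal H^i(Y)$ is $k$ for $i=0,-3$ and is zero otherwise;*
2. *$\gamma_X\circ u=\gamma_X\circ w$, and this class is nonzero in $\mathcal H^0(Y)$.*

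*Proof.* Put $C'=C\otimes C$, $S'=S\otimes S$ and $N=C'/(I\otimes I)$. The bimodule $N$ is perfect on each side, since $C'$ and $I\otimes I$ are projective on each side. By 2.2(2), 2.2(3) and the Künneth formula, $\operatorname{Ext}^i_{C'}(S',N\otimes^{\mathbf L}_{C'}S')$ is $k$ for $i=0,3$ and is zero otherwise.

By 2.2(1), the map $b$ induces a quasi-isomorphism
$$S^*\otimes^{\mathbf L}_CI\otimes^{\mathbf L}_CS\to S^*\otimes^{\mathbf L}_CS .$$
Its tensor square is also a quasi-isomorphism. Hence $S'^*\otimes^{\mathbf L}_{C'}N\otimes^{\mathbf L}_{C'}S'\simeq0$.

Set $Y=N[3]\otimes P$. Then $X^*\otimes^{\mathbf L}_BY\otimes^{\mathbf L}_BX\simeq0$. Since $P\otimes_Ak=Ay$, the sequence (1.1) gives
$$\mathcal H^i(Y)\cong\operatorname{Ext}^i_B(X,Y\otimes^{\mathbf L}_BX)\cong\operatorname{Ext}^{i+3}_{C'}(S',N\otimes^{\mathbf L}_{C'}S')\otimes\operatorname{Hom}_A(k,Ay).$$
This proves (1).

By 2.2(4), the composite of $a\otimes a:C'\to(I\otimes I)[4]$ with $(b\otimes b)[4]$ is zero. Hence $a\otimes a$ factors as
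$$C'\xrightarrow{\ \beta\ }N[3]\to(I\otimes I)[4].$$
We have $\beta_{S'}\neq0$ because $a_S\otimes a_S\neq0$. Put $\gamma=\beta\otimes\ell$. The map $\ell\otimes_Ak$ sends both $u$ and $w$ to $xy$. So $\gamma_X\circ u$ and $\gamma_X\circ w$ both equal $\beta_{S'}\otimes(1\mapsto xy)$, which proves (2). ∎

Complete $\gamma$ to a triangle
$$G\xrightarrow{\ \pi\ }V\xrightarrow{\ \gamma\ }Y\to G[1]$$
in $\mathrm D^b(B^e)$. The complex $G$ is perfect on each side. By 3.2(2) there is $v\in\mathcal H^0(G)$ with $\pi_*(v)=w-u$. Define
$$\delta^i:\mathcal H^i\oplus\mathcal H^i\to\mathcal H^i(G),\qquad \delta^i(f,h)=(G\otimes f)\circ v-v\circ h .$$

**3.3 Lemma.** *The map $\delta^i$ is bijective for $i\neq0,-2$. The map $\delta^0$ is surjective with one dimensional kernel, and $\delta^{-2}$ is injective with one dimensional cokernel. The map $h\mapsto v\circ h$ is injective in every degree.*

*Proof.* For a graded $B$-module $L$, sending an element $m$ of weight $d$ to $q^{-d}w\otimes m$ defines an isomorphism $L\to Bw\otimes_BL$. Apply this to a graded complete resolution of $X$. For $f\in\mathcal H^i$ we obtain
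$$(V\otimes f)\circ u=u\circ f,\qquad (V\otimes f)\circ w=w\circ\sigma(f),$$
where $\sigma$ multiplies the weight $d$ part of $\mathcal H^i$ by $q^d$. Thus, in $\mathcal H^i(V)=u\mathcal H^i\oplus w\mathcal H^i$,
$$\pi_*\delta^i(f,h)=w\circ(\sigma f-h)-u\circ(f-h).$$
This gives the last assertion of the lemma.

It also shows that $\pi_*\delta^i$ and $\sigma-1$ have isomorphic kernels and isomorphic cokernels. Now use 3.1 and the fact that $q$ has infinite order. We find that $\pi_*\delta^i$ is bijective for $i\neq0$, and that $\pi_*\delta^0$ has one dimensional kernel and cokernel.

Consider the exact sequence
$$\mathcal H^{i-1}(V)\xrightarrow{\gamma_*}\mathcal H^{i-1}(Y)\to\mathcal H^i(G)\xrightarrow{\pi_*}\mathcal H^i(V)\xrightarrow{\gamma_*}\mathcal H^i(Y).$$
In nonzero degrees $\pi_*$ is surjective, so $\gamma_*$ vanishes there. In degree zero $\gamma_*$ is surjective by 3.2. By 3.2(1), then, $\pi_*$ is injective except in degree $-2$, where its kernel is one dimensional. This settles every degree $i\neq0$.

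In degree zero, the image of $\pi_*$ has codimension one. It contains the image of $\pi_*\delta^0$, which also has codimension one, so the two agree. As $\pi_*$ is injective in this degree, $\delta^0$ is surjective with one dimensional kernel. ∎

**3.4 Theorem.** *There are an $A^{\otimes3}$-triangular algebra $\Lambda$ and an object $Z\in\operatorname{Sg}(\Lambda)$ such that $\widehat{\operatorname{Ext}}{}^i_\Lambda(Z,Z)$ is $k$ for $i=0,-1$ and is zero otherwise.*

*Proof.* Take a projective resolution $\mathbf P\to G$ over $B^e$. For large $t$, the bimodule $F=\operatorname{coker}(\mathbf P_{t+1}\to\mathbf P_t)$ is projective on each side, and there is a triangle $\mathbf P_{<t}\to G\to F[t]$. Its first term is perfect over $B^e$. Hence $G$ and $F[t]$ define isomorphic functors on $\operatorname{Sg}(B)$. Let
$$\Lambda=\begin{pmatrix}B&0\\F&B\end{pmatrix},$$
with diagonal idempotents $f_1,f_2$. This algebra is $A^{\otimes3}$-triangular.

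The functor $L_j=\Lambda f_j\otimes_B-$ is left adjoint to $N\mapsto f_jN$. Both are exact and preserve projectives. Put $Z_1=L_1(X[t])$ and $Z_2=L_2(X)$. Adjunction gives
$$\widehat{\operatorname{Ext}}{}^i_\Lambda(Z_j,Z_j)=\mathcal H^i,\qquad \widehat{\operatorname{Ext}}{}^i_\Lambda(Z_1,Z_2)=0,\qquad \widehat{\operatorname{Ext}}{}^i_\Lambda(Z_2,Z_1)=\mathcal H^i(G).$$
Under these identifications, composition with $v:Z_2\to Z_1$ on either side gives, up to sign, the two terms of $\delta^i$.

Let $Z$ be the cone of $v$. Then $\widehat{\operatorname{Ext}}{}^i_\Lambda(Z_1,Z)=\mathcal H^i$. By the last assertion of 3.3, $\widehat{\operatorname{Ext}}{}^i_\Lambda(Z_2,Z)=\mathcal H^i(G)/v\mathcal H^i$. So there is an exact sequence
$$\cdots\to\widehat{\operatorname{Ext}}{}^i_\Lambda(Z,Z)\to\mathcal H^i\to\mathcal H^i(G)/v\mathcal H^i\to\widehat{\operatorname{Ext}}{}^{i+1}_\Lambda(Z,Z)\to\cdots .$$
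The kernel and cokernel of the middle map are isomorphic to those of $\delta^i$. The theorem now follows from 3.3. ∎

## 4. Vanishing of Ext over Local Symmetric Algebras

To make a triangular algebra local, we identify its diagonal entries with one another. Done directly, this would create new cohomology between different entries. We avoid that by first adding many spare tensor factors, and then permuting the factors differently at each entry.

**4.1 Theorem.** *Let $\Lambda$ be a $Q$-triangular algebra. There are a local symmetric algebra $T$, an integer $d\geq1$, and an exact functor $\Phi:\operatorname{Sg}(\Lambda)\to\operatorname{Sg}(T)$ such that, for all $Z,Z'$ and all $i$,*
$$\widehat{\operatorname{Ext}}{}^i_T(\Phi Z,\Phi Z')\cong\widehat{\operatorname{Ext}}{}^i_\Lambda(Z,Z')^{\oplus d}\oplus\widehat{\operatorname{Ext}}{}^i_\Lambda(Z,D\Lambda\otimes^{\mathbf L}_\Lambda Z')^{\oplus d}.$$

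*Proof.* Let $e_1,\dots,e_n$ be the idempotents of $\Lambda$. Put $m=n^2$ and
$$\Omega=Q^{\otimes m},\qquad W=Q^{\otimes(m-1)},\qquad d=\dim_kW.$$
Number the factors of $\Omega$ by $1,\dots,m$, and those of $Q\otimes W$ by $0,\dots,m-1$. Since $n(n-1)\leq m-1$, there are bijections $\pi_1,\dots,\pi_n:\{1,\dots,m\}\to\{0,\dots,m-1\}$ such that
$$\pi_i(i)=0,\quad\text{and the } n \text{ sets }\ \pi_i(\{1,\dots,n\}\setminus\{i\})\ \text{ are pairwise disjoint.}\tag{4.1.1}$$
Moving the factors according to $\pi_i$ gives an isomorphism $\varphi_i:\Omega\to e_i\Lambda e_i\otimes W$.

The sum $\Delta=\sum_i\varphi_i$ is an injective algebra map $\Omega\to\Lambda\otimes W$. Let
$$R=\Delta(\Omega)\ \oplus\ \bigoplus_{s>t}\,(e_s\Lambda e_t\otimes W)\ \subseteq\ \Lambda\otimes W .\tag{4.1.2}$$
The sum over $s>t$ is a nilpotent ideal of $\Lambda\otimes W$, and $\Omega$ is local. Hence $R$ is a local algebra. Its trivial extension $T=R\ltimes DR$ is local and symmetric.

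Next we define $\psi:\Lambda\otimes W\to\mathrm M_n(R)$. An element $\lambda\in e_i\Lambda e_j\otimes W$ goes to the matrix supported in position $(i,j)$ whose entry is $\lambda$ if $i>j$, and $\Delta\varphi_i^{-1}(\lambda)$ if $i=j$. The element $\Delta(\omega)$ multiplies $e_s\Lambda e_t\otimes W$ by $\varphi_s(\omega)$ on the left and by $\varphi_t(\omega)$ on the right. It follows that $\psi$ is an injective algebra map. Restricting the actions to $\Lambda=\Lambda\otimes1$ gives an exact sequence of $\Lambda$-bimodules
$$0\to\Lambda^{\oplus d}\xrightarrow{\ \psi\ }\mathrm M_n(R)\to N\to0.\tag{4.1.3}$$

We claim that every $e_iNe_j$ is free over $Q^e$. The bimodule $e_i\mathrm M_n(R)e_j$ is $R$, on which $Q$ acts from the left through the $i$th factor of $\Omega$ and from the right through the $j$th. The decomposition (4.1.2) respects both actions. Passing to $e_iNe_j$ removes the summand $\Delta(\Omega)$ if $i=j$, and the summand with $(s,t)=(i,j)$ if $i>j$. The remaining summands are of four kinds.

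1. The summand $\Delta(\Omega)$, with $i\neq j$. The actions are on different factors of $\Omega$.
2. A summand $e_s\Lambda e_t\otimes W$ with $s=i$ and $t\neq j$. The left action is on $e_s\Lambda e_t$, and the right action is on a factor of $W$.
3. A summand with $s\neq i$ and $t=j$. The left action is on a factor of $W$, and the right action is on $e_s\Lambda e_t$.
4. A summand with $s\neq i$ and $t\neq j$. The actions are on the factors $\pi_s(i)$ and $\pi_t(j)$ of $W$. These differ by (4.1.1), because $s\neq t$.

In each case the summand is the tensor product of a free left $Q$-module and a free right $Q$-module. This proves the claim. By 1.4, applied to $\Lambda^e$, both $N$ and $DN$ are perfect over $\Lambda^e$.

Let $L$ be the space of row vectors of length $n$ over $T$. It is a free left $T$-module, and a right $\Lambda$-module through $\psi$. By (4.1.2), $R$ is free on either side over each tensor factor of $\Omega$. The same is then true of $DR$ and of $T$. So by 1.4 both the right $\Lambda$-module $L$ and the left $\Lambda$-module $\operatorname{Hom}_T(L,T)$ are perfect. Therefore $\Phi=L\otimes^{\mathbf L}_\Lambda-$ and $\operatorname{Hom}_T(L,-)$ induce adjoint functors between $\operatorname{Sg}(\Lambda)$ and $\operatorname{Sg}(T)$. This gives
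$$\widehat{\operatorname{Ext}}{}^i_T(\Phi Z,\Phi Z')\cong\widehat{\operatorname{Ext}}{}^i_\Lambda\big(Z,\ \mathrm M_n(T)\otimes^{\mathbf L}_\Lambda Z'\big).$$

By the trace pairing, $\mathrm M_n(T)\cong\mathrm M_n(R)\oplus D\mathrm M_n(R)$ as $\Lambda$-bimodules. Since $N$ and $DN$ act as zero on $\operatorname{Sg}(\Lambda)$, the sequence (4.1.3) and its dual yield
$$\mathrm M_n(T)\otimes^{\mathbf L}_\Lambda Z'\cong Z'^{\oplus d}\oplus(D\Lambda\otimes^{\mathbf L}_\Lambda Z')^{\oplus d}\quad\text{in }\operatorname{Sg}(\Lambda).\qquad∎$$

We can now prove the main theorem.

**4.2 Theorem.** *Let $k$ be a field that is not algebraic over a finite field, and let $r\geq1$. There are a local symmetric $k$-algebra $T$ and pairwise non-isomorphic, indecomposable, non-free $T$-modules $M_1,\dots,M_r$ with $\operatorname{Ext}^i_T(M_a,M_b)=0$ for all $i>0$ and all $a,b$.*

*Proof.* Take $\Lambda$ and $Z$ from 3.4. For $i\geq1$ we have $\widehat{\operatorname{Ext}}{}^i_\Lambda(Z,Z)=0$. Since $-i-1\leq-2$, Lemma 1.2 also gives $\widehat{\operatorname{Ext}}{}^i_\Lambda(Z,D\Lambda\otimes^{\mathbf L}_\Lambda Z)=0$.

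The direct product $\Lambda^r$ is again $A^{\otimes3}$-triangular. Let $Z_a$ be the copy of $Z$ over its $a$th factor, and apply 4.1 to $\Lambda^r$. We obtain
$$\widehat{\operatorname{Ext}}{}^i_T(\Phi Z_a,\Phi Z_b)=0\quad\text{if } i>0\text{ or }a\neq b,\qquad \widehat{\operatorname{Ext}}{}^0_T(\Phi Z_a,\Phi Z_a)\neq0 .$$
As $T$ is self-injective, $\Phi Z_a$ is represented by a non-free module. Let $M_a$ be an indecomposable non-free summand of it. Then $\operatorname{Ext}^i_T(M_a,M_b)=0$ for $i>0$. For $a\neq b$, every map $M_a\to M_b$ factors through a free module, so these modules are not isomorphic. ∎

The Nakayama conjecture asserts that an algebra is self-injective if all terms of its minimal injective resolution are projective, that is, if its dominant dimension is infinite.

**4.3 Corollary.** *Let $k$ be as in 4.2. For every $n\geq2$ there is a connected $k$-algebra with exactly $n$ simple modules that has infinite dominant dimension and is not self-injective. No such algebra exists for $n=1$.*

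*Proof.* Take $r=n-1$ in 4.2. Put $M=M_1\oplus\dots\oplus M_r$ and $\Gamma=\operatorname{End}_T(T\oplus M)^{\mathrm{op}}$. This algebra is connected and has $n$ simple modules.

By Müller's theorem [Mü], the endomorphism algebra of a generator-cogenerator with no self-extensions in positive degrees has infinite dominant dimension. Under the Morita–Tachikawa correspondence [Ta], the projective-injective $\Gamma$-modules are the modules $\operatorname{Hom}_T(T\oplus M,J)$ with $J$ injective. So the projective module $\operatorname{Hom}_T(T\oplus M,M_1)$ is not injective.

Finally, an algebra with one simple module has only one indecomposable projective module. If its dominant dimension is positive, that module is injective. ∎

## 5. Questions

The construction leaves several cases open. The one closest to [HJ] is the first.

1. Can $T$ in Theorem 4.2 be commutative? The proof of 4.1 depends on the left and right actions being different.
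2. Does Tachikawa's second conjecture hold over finite fields? Both 2.2 and 3.3 require $q$ to have infinite order.
3. What is the least Loewy length of a local counterexample? By [Ho] it is at least four.
4. If a local algebra $R$ satisfies $\operatorname{Ext}^i_R(DR,R)=0$ for all $i>0$, must it be self-injective? This is the local case of Tachikawa's first conjecture.
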